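\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amssymb,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\def\T{\mathbb T}\def\Z{\mathbb Z}\def\N{\mathbb N}\def\R{\mathbb R}
\def\e{\varepsilon}\def\s{\sigma}\def\l{\lambda}\def\g{\gamma}\def\d{\delta}
\def\HH{\mathsf H}\def\V{\mathcal V}\def\PP{\mathcal P}\def\L{\mathcal L}\def\O{\mathcal O}
\def\Re{\operatorname{Re}}\def\Im{\operatorname{Im}}
\newcommand{\wick}[1]{{:}\,#1\,{:}}

\title[Normal forms for the 2D Gibbs dynamics]{Birkhoff normal forms of every order for the Gibbs dynamics of the two-dimensional NLS at low temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Wick ordered defocusing NLS on $\T^2$, with any odd power, and its Gibbs measure at inverse temperature $\beta$. For almost every positive chemical potential and every $r$, we prove that the low phonon energies are almost conserved for times $\beta^r$, uniformly in the ultraviolet cut-off. We also treat states excited well above the thermal level.
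\end{abstract}

\maketitle

\section{Introduction}

We consider the defocusing nonlinear Schr\"odinger equation
\begin{equation}\label{nls}
i\partial_tu=-\Delta u+\wick{|u|^{2p}u}-\mu u,\qquad x\in\T^2=(\R/2\pi\Z)^2,
\end{equation}
where $p\ge1$ is an integer and $\mu>0$ is the chemical potential. The last term only rotates the phase of the solutions, but it enters the Gibbs measure. The colons denote Wick ordering: for a polynomial $P$ in $(u,\bar u)$ we put $\wick{P}_\varsigma=e^{-\varsigma\partial_u\partial_{\bar u}}P$.

Let $E_N$ be the span of the $e^{in\cdot x}$ with $|n|\le N$, where $N\geq2$, and let $\beta>0$. Set $\rho=\mu^{1/p}$ and
$$
U(y)=\frac{y^{p+1}}{p+1}-\mu y+\frac{p\rho^{p+1}}{p+1},\qquad \varsigma_N=\frac1\beta\sum_{|n|\le N}\frac1{1+|n|^2}.
$$
On $[0,\infty)$ the function $U$ is non-negative and has a double zero at $\rho$. The truncation of \eqref{nls} is the Hamiltonian system $i\dot u_n=\partial_{\bar u_n}H_N$ on $E_N$. Its energy and its invariant Gibbs measure are
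\begin{equation}\label{gibbs}
H_N(u)=\int_{\T^2}|\nabla u|^2+\wick{U(|u|^2)}_{\varsigma_N}\,dx,\qquad \nu_N(du)=Z_N^{-1}e^{-\beta H_N(u)}du.
\end{equation}
As $N\to\infty$ these measures converge to a measure $\nu_\infty$ which gives no mass to $L^2(\T^2)$. A global flow on its support was constructed by Bourgain \cite{Bo} for $p=1$, and by Deng, Nahmod and Yue \cite{DNY} for all $p$.

Invariance does not tell how fast the system relaxes, if it relaxes at all. The ergodic properties of such flows have been an open question since the work of Lebowitz, Rose and Speer \cite{LRS}. At low temperature the problem is perturbative, and one may ask whether Birkhoff normal forms rule out relaxation on every polynomial time scale, as they do for smooth data. We answer this question affirmatively.

For smooth data the theory is classical, see Bambusi and Gr\'ebert \cite{BaG}. Faou, Gauckler and Lubich \cite{FGL} applied it to the cubic NLS near a plane wave. They reached times $\e^{-r}$ for perturbations of size $\e$ in $H^s$, with $s$ large depending on $r$. Bernier and Gr\'ebert \cite{BeG} controlled the low modes of small $H^1$ solutions, including those of NLS on $\T^2$ with a random convolution potential. See also \cite{BGRi} for the Klein--Gordon equation on the sphere, and \cite{BGRo} for the quintic NLS on the circle with a random potential in $H^s$, $s>2/5$. None of these results applies to thermal data on $\T^2$, which have negative regularity. For Gibbs data the closest result is due to Bambusi, Maiocchi and Turri \cite{BMT}, who proved that the Fourier actions of the one-dimensional NLS are almost conserved up to times $\beta^{2+1/10}$. It builds on work for chains of oscillators \cite{CM,MBC}; see also \cite{GMMP}. We know of no earlier result of this kind, on any long time scale, for the two-dimensional Gibbs dynamics.

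For large $\beta$ a typical field is a constant of modulus close to $\sqrt\rho$, plus a small rough fluctuation. The normal modes of the fluctuation are the Bogoliubov phonons. For $\l\in\N$ put
$$
g=p\mu,\qquad \omega_\l=\sqrt{\l^2+2g\l},\qquad \tanh2\vartheta_\l=\frac g{\l+g}.
$$
When $u_0\ne0$ we define, for $n\neq0$,
\begin{equation}\label{actions}
w_n=\beta^{1/2}\frac{\bar u_0}{|u_0|}u_n,\qquad z_n=\cosh\vartheta_{|n|^2}\,w_n+\sinh\vartheta_{|n|^2}\,\bar w_{-n},\qquad J_\l(u)=\sum_{|n|^2=\l}|z_n|^2.
\end{equation}
Thus $\omega_\l J_\l$ is the energy of the phonons of frequency $\omega_\l$, in units of the temperature.

\begin{theorem}\label{main}
Let $p\ge1$. For almost every $\mu>0$, every $r\in\N$ and every $\eta\in(0,1/4)$ there are $c,\beta_0>0$ with the following property. Let $\beta\ge\beta_0$, $N\ge2$, and let $f\in E_N$ satisfy $\|f\|_{H^1}\le\beta^c$. Let $u(t)$ be the solution of the truncated equation with datum $u+\beta^{-1/2}f$, where $u$ has law $\nu_N$. Then, with probability at least $1-e^{-\beta^c}$,
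\begin{equation}\label{stab}
\sup_{|t|\le\beta^r}\ \max_{\l\le\beta^c}\,\big|J_\l(u(t))-J_\l(u(0))\big|\le\beta^{-\frac12+\eta}.
\end{equation}
\end{theorem}

\begin{corollary}\label{cor}
The same statement holds for $N=\infty$ and $f\in H^1(\T^2)$. Here $u(t)$ is the solution constructed in \cite{Bo,DNY}, and the supremum runs over the times at which $u_0(t)\ne0$.
\end{corollary}

The equation has no external potential, and the only generic parameter is the chemical potential. For a fixed non-empty shell, the laws of $J_\l$ under $\nu_N$ are tight and do not concentrate at a point as $\beta\to\infty$ (this follows from Proposition \ref{density}). So the case $f=0$ says that the equilibrium fluctuations of $J_\l$ are frozen for longer than any power of $\beta$. The choice $f=Ae^{ik\cdot x}$, with $k\ne0$ fixed and $A$ a small power of $\beta$, gives one shell about $A^2$ times its thermal energy. This excess is not damped on any polynomial time scale either.

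The theorem does not decide whether $\nu_\infty$ is ergodic. It also says nothing about exchanges inside a shell, whose modes all have the same frequency.

For the excited states we use an idea of Genovese, Luc\`a and Montalto \cite{GLM}, who studied the first Birkhoff map of the one-dimensional NLS by means of Tzvetkov's quasi-invariance argument \cite{Tz}. The flow of a Hamiltonian $F$ changes the Gibbs measure only through the bracket of $F$ with the energy. It is enough to estimate this bracket at time zero, in the Gibbs measure, where Wick's formula replaces pointwise bounds. The same bracket is also the derivative of $F$ along the NLS flow, and we construct corrections $F$ of the $J_\l$ which make it as small as any power of $\beta^{-1}$. The transport argument itself then takes us from equilibrium to the excited states.

Two further tools are borrowed. The elimination of the zero mode is that of \cite{FGL}. The strong form of the non-resonance condition, and the use of an auxiliary cut-off which costs only logarithms, come from \cite{BeG}. What makes the rough case accessible is that polynomials with bounded coefficients and zero momentum are stable under brackets and have logarithmic size in two dimensions, while Wick ordering makes the frequencies above the auxiliary cut-off negligible, uniformly in $N$.

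Section \ref{s:red} contains the reduction to the phonon variables and Section \ref{s:nf} the normal form. The probabilistic bounds are in Section \ref{s:prob} and the transport estimate is in Section \ref{s:qi}. The main results are proved in Section \ref{s:end}.

\subsection*{Notations}
The measure $dx$ is normalised, $u_n$ are the Fourier coefficients of $u$, and $\Pi_K$ is the projection onto $E_K$. We put
$$
\e=\beta^{-1/2},\qquad \s_K=\sum_{0<|n|\le K}|n|^{-2}\simeq\log K\quad(K\ge2).
$$
We always assume $\e\le1$. The constants $C,c$ and those implicit in $\lesssim$ may depend on $p,\mu,r,\eta$ and on the degrees of the polynomials involved. They never depend on $N$, $K$, $\beta$ or $\l$. We write $z^+=z$, $z^-=\bar z$ and
$$
\{P,Q\}=-i\sum_{n\ne0}\big(\partial_{w_n}P\,\partial_{\bar w_n}Q-\partial_{\bar w_n}P\,\partial_{w_n}Q\big).
$$
We shall use hypercontractivity \cite[Theorem 5.10]{Ja}: a polynomial $X$ of degree at most $d$ in Gaussian variables satisfies
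\begin{equation}\label{hyper}
\|X\|_{L^s}\le s^{d/2}\|X\|_{L^2},\qquad s\ge2.
\end{equation}

\section{The reduced Hamiltonian}\label{s:red}

The data whose orbit meets $\{u_0=0\}$ form a Lebesgue null subset of $E_N$, because $\{u_0=0\}$ has real codimension two. We discard them and write
$$
u=e^{i\varphi}(a+\e w),\qquad a>0,\qquad \int w\,dx=0,
$$
in agreement with \eqref{actions}. For $2\le K\le N$ and $2\le j+l\le2p+2$ let
$$
B^K_{jl}=\int\wick{(\Pi_Kw)^j(\overline{\Pi_Kw})^l}_{\s_K}\,dx,\qquad Y^K=B^K_{11}=\|\Pi_Kw\|_{L^2}^2-\s_K.
$$
We denote by $B^K$ the vector of all the $B^K_{jl}$, and we omit the superscript when $K=N$. Finally we define $\xi\in\R$ by
\begin{equation}\label{xi}
a^2=\rho+\e\xi-\e^2Y.
\end{equation}

\begin{proposition}\label{red}
Let $\HH$ be the function $\beta H_N$ written in the variables $(\xi,w)$.

$(i)$ The variable $\xi$ is conserved and $i\dot w_n=\partial_{\bar w_n}\HH$. The Lebesgue measure on $E_N$ is a constant multiple of $1_{\{a^2>0\}}\,d\varphi\,d\xi\,dw$.

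$(ii)$ We have $\HH=\sum|n|^2|w_n|^2+\V$ with $\V=V(\e,\xi,a,B)$. Here $V$ is a polynomial whose degree and coefficients are bounded uniformly in $N$, and for some polynomial $V_0$
$$
V(0,\xi,\sqrt\rho,B)=g\,(Y+\Re B_{20})+V_0(\xi).
$$
\end{proposition}

\begin{proof}
The conserved mass is $M=\|u\|_{L^2}^2=\rho+\e\xi+\e^2\s_N$. Since
$$
\Im\sum\bar u_n\,du_n=M\,d\varphi+\e^2\Im\sum\bar w_n\,dw_n,
$$
the coordinates $(M,\varphi,\e w)$ are canonical. This gives $(i)$.

Write $\varsigma_N=\e^2(\s_N+b)$, where $b$ is bounded uniformly in $N$. By Taylor's formula,
\begin{equation}\label{taylor}
\wick{U(|a+\e\Pi_Kw|^2)}_{\e^2(\s_K+b)}=\sum_{j,l}\e^{j+l}\,U_{jl}\;\wick{(\Pi_Kw)^j(\overline{\Pi_Kw})^l}_{\s_K},
\end{equation}
where $U_{jl}$ is the value at $u=a$ of $\partial_u^j\partial_{\bar u}^l\,\wick{U(|u|^2)}_{\e^2b}/(j!\,l!)$. It is a polynomial in $(a,\e^2b)$ which does not depend on $K$. The terms with $j+l=1$ have zero integral, so
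\begin{equation}\label{V}
\V=\e^{-2}U_{00}+\sum_{j+l\ge2}\e^{j+l-2}U_{jl}B_{jl}.
\end{equation}
Now $U_{00}-U(a^2)$ is divisible by $\e^2$, and $U(a^2)$ is divisible by $(a^2-\rho)^2=\e^2(\xi-\e Y)^2$. Hence \eqref{V} is a polynomial of the stated form. At $\e=0$ and $a=\sqrt\rho$ we have $U_{11}=2U_{20}=2U_{02}=\rho U''(\rho)=g$.
\end{proof}

In particular the time derivative of a function $X(\xi,w)$ is $\L X:=\{X,\HH\}$, the bracket being taken at fixed $\xi$. The map $w\mapsto z$ in \eqref{actions} is canonical. Since $\omega_\l\cosh2\vartheta_\l=\l+g$ and $\omega_\l\sinh2\vartheta_\l=g$, we have
\begin{equation}\label{bog}
\sum_{0<|n|\le K}|n|^2|w_n|^2+g(Y^K+\Re B^K_{20})=\HH_2^K-g\s_K,\qquad \HH_2^K:=\sum_{0<|n|\le K}\omega_{|n|^2}|z_n|^2.
\end{equation}

We next replace $a$ by a polynomial. Fix $q\in\N$. Write $a=\sqrt\rho\,\sqrt{1+\zeta}$ with $\zeta=(\e\xi-\e^2Y)/\rho$, and let $a_q$ be the Taylor polynomial of order $q$ of $a$ in $\zeta$. Then
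$$
V(\e,\xi,a_q,B)=V(0,\xi,\sqrt\rho,B)+h(\e,\xi,B),\qquad h=\sum_{j\ge1}\e^jh_j(\xi,B),
$$
where the sum is finite and the $h_j$ are polynomials. Therefore
\begin{equation}\label{split}
\HH=\HH_2^N+h(\e,\xi,B)+R(\e,\xi,B)+(\text{a function of }\xi),
\end{equation}
with $R=V(\e,\xi,a,B)-V(\e,\xi,a_q,B)$. This remainder is $a-a_q$ times a polynomial in $(\e,\xi,a,B)$. Also $\partial_Ya=-\e^2/(2a)$. For $|\zeta|\le1/2$ we have $|a-a_q|\lesssim|\zeta|^{q+1}$ and $|\partial_Y(a-a_q)|\lesssim\e^2|\zeta|^q$. Hence
\begin{equation}\label{R}
|\partial_BR|\lesssim(1+|\xi|+|B|)^C\times
\begin{cases}
1+a^{-1}&\text{always},\\
\e^{q+1}&\text{if }|\zeta|\le1/2.
\end{cases}
\end{equation}
The normal form will be applied to the polynomial Hamiltonian
\begin{equation}\label{HK}
\HH^K=\HH_2^K+\sum_{j\ge1}\e^jP_j,\qquad P_j=h_j(\xi,B^K).
\end{equation}

\section{The normal form of arbitrary order}\label{s:nf}

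Let $\PP_K$ be the space of finite sums of expressions
$$
\xi^m\sum_{\substack{0<|n_1|,\dots,|n_d|\le K\\ \iota_1n_1+\dots+\iota_dn_d=0}}c(n_1,\dots,n_d)\,z_{n_1}^{\iota_1}\cdots z_{n_d}^{\iota_d},\qquad m,d\ge0,\quad\iota\in\{\pm\}^d,
$$
with one expression for each triple $(m,d,\iota)$. For $P\in\PP_K$ let $[P]$ be the least value of $\max|c|$ over such representations. Using $w$ in place of $z$ gives the same space and an equivalent norm, since the $\vartheta_\l$ are bounded. For polynomials of bounded degree,
\begin{equation}\label{alg}
[PQ]+[\{P,Q\}]\lesssim[P][Q].
\end{equation}
Indeed, by the zero momentum condition, the index contracted in the bracket is determined by the remaining indices of $P$. In particular $[B_{jl}^K]+[P_j]\lesssim\s_K^C$.

In this section we construct the corrected actions.

\begin{proposition}\label{nf}
For almost every $\mu>0$ and every $q\in\N$ there are $C_*,c_*,\alpha>0$ such that the following holds. Let $2\le K\le N$, $\d\in(0,1)$ and $\l\le\min\{K^2,(c_*/\d)^{1/\alpha}\}$. There are $F_0=J_\l$ and $F_1,\dots,F_q\in\PP_K$, of degree at most $C_*$, with $[F_m]\lesssim(\s_K/\d)^{C_*}$, such that $F=\sum_{m\le q}\e^mF_m$ satisfies
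\begin{equation}\label{bracket}
\{F,\HH^K\}=\sum_{\substack{m\le q,\ j\ge1\\ m+j>q}}\e^{m+j}\{F_m,P_j\}.
\end{equation}
\end{proposition}

We need a bound on the small divisors which depends only on the lowest frequency involved. The second half of its proof is the argument of \cite{BeG}.

\begin{lemma}\label{nonres}
For almost every $g>0$ and every $D\in\N$ there are $c_*,\alpha>0$ such that
$$
\Big|\sum_\l k_\l\omega_\l\Big|\ge c_*\,(\min\operatorname{supp}k)^{-\alpha}
$$
for all non-zero integer sequences $k=(k_\l)_{\l\ge1}$ with $\sum|k_\l|\le D$.
\end{lemma}

\begin{proof}
Let $g$ vary in a compact interval $I\subset(0,\infty)$. For $k$ as above with support in $[1,\Lambda]$, and integers $j,j'$ with $|j'|\le D$, put
$$
\psi(g)=j+j'g+\sum k_\l\omega_\l(g).
$$
We have $\partial_g^m\omega_\l=b_m\omega_\l x_\l^m$ with $b_m\ne0$ and $x_\l=(\l+2g)^{-1}$. So $|\psi^{(m)}|\lesssim1$ for $2\le m\le D+2$. The nodes $x_\l$ are at mutual distance $\gtrsim\Lambda^{-2}$, and $\omega_\l x_\l^2\gtrsim\Lambda^{-1}$. Inverting the Vandermonde matrix we get
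$$
\max_{2\le m\le D+1}|\psi^{(m)}(g)|\gtrsim\Lambda^{-2D},\qquad g\in I.
$$
Hence $I$ splits into $O(\Lambda^{2D})$ intervals, on each of which one of these derivatives is $\gtrsim\Lambda^{-2D}$ in modulus. The van der Corput sublevel estimate gives, for $\tau>2D$,
$$
\big|\{g\in I:|\psi(g)|\le\Lambda^{-\tau}\}\big|\lesssim\Lambda^{2D}\Lambda^{-(\tau-2D)/(D+1)}.
$$
This set is empty unless $|j|\lesssim\Lambda$, so only $O(\Lambda^{D+1})$ triples $(j,j',k)$ matter. For $\tau$ large the total measure is summable over $\Lambda\in\N$. Moreover the zero set of each $\psi$ is null. By the Borel--Cantelli lemma, for almost every $g$ there is $c_1>0$ such that
\begin{equation}\label{weak}
|\psi(g)|\ge c_1\Lambda^{-\tau}\qquad\text{for all }\Lambda,j,j',k.
\end{equation}

Now let $\l_1<\dots<\l_d$ be the support of $k$. Let $m$ be the first index such that either $m=d$ or $\l_{m+1}>2Dg^2c_1^{-1}\l_m^\tau$. Then $\l_m\lesssim\l_1^{\tau^D}$. Since $|\omega_\l-\l-g|\le g^2/\l$, the terms with $\l>\l_m$ add up to a number $j+j'g$, with $|j'|\le D$, plus an error of at most $c_1\l_m^{-\tau}/2$. By \eqref{weak} with $\Lambda=\l_m$, we find $|\sum k_\l\omega_\l|\ge c_1\l_m^{-\tau}/2$. The lemma follows with $\alpha=\tau^{D+1}$.
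\end{proof}

\begin{proof}[Proof of Proposition \ref{nf}]
To a monomial $\mathfrak m=\xi^mz_{n_1}^{\iota_1}\cdots z_{n_d}^{\iota_d}$ we attach the numbers $k_\l=\sum_{|n_i|^2=\l}\iota_i$ and $\Omega=\sum k_\l\omega_\l$. Then
$$
\{\HH_2^K,\mathfrak m\}=i\Omega\,\mathfrak m,\qquad\{J_\l,\mathfrak m\}=ik_\l\,\mathfrak m.
$$
We work with formal power series in $\e$, keeping $\d$ fixed, and we write $\mathrm{ad}_\chi=\{\cdot,\chi\}$.

Start from $\HH^{(0)}=\HH^K$. For $1\le j\le q$ let $Q_j$ be the coefficient of $\e^j$ in $\HH^{(j-1)}$. Let $Z_j$ be the sum of the monomials of $Q_j$ with $|\Omega|<\d$. Let $\chi_j$ be the sum of the other monomials, each multiplied by $i/\Omega$. Then
$$
\{\HH_2^K,\chi_j\}+Q_j=Z_j,\qquad [Z_j]\le[Q_j],\qquad[\chi_j]\le\d^{-1}[Q_j].
$$
Set $\HH^{(j)}=\exp(\e^j\mathrm{ad}_{\chi_j})\HH^{(j-1)}$. The polynomial $\HH_2^K$, whose coefficients are large, enters the new terms only through $\{\HH_2^K,\chi_j\}=Z_j-Q_j$. So \eqref{alg} and induction show that all $Z_j$ and $\chi_j$ belong to $\PP_K$, with norm $\lesssim(\s_K/\d)^C$ and with degree at most some $D=D(p,q)$. With $\mathcal T=\exp(\e^q\mathrm{ad}_{\chi_q})\cdots\exp(\e\,\mathrm{ad}_{\chi_1})$ we obtain
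$$
\mathcal T\HH^K=\HH_2^K+\sum_{j\le q}\e^jZ_j\mod\e^{q+1}.
$$

Apply Lemma \ref{nonres} with this $D$. A monomial of degree at most $D$ with $k_\l\ne0$ has $|\Omega|\ge c_*\l^{-\alpha}\ge\d$. Hence $\{J_\l,Z_j\}=0$ for all $j$. Since $\mathcal T$ preserves brackets,
$$
\{\mathcal T^{-1}J_\l,\HH^K\}=\mathcal T^{-1}\{J_\l,\mathcal T\HH^K\}=0\mod\e^{q+1}.
$$
Let $F$ be the truncation of $\mathcal T^{-1}J_\l$ at order $q$. Its coefficients obey the stated bounds by \eqref{alg}. The terms of order at most $q$ in $\{F,\HH^K\}$ cancel, and they include all those containing $\HH_2^K$. What remains is \eqref{bracket}.
\end{proof}

Thus $F$ is the Taylor polynomial of $J_\l$ composed with the inverse of the Birkhoff map generated by $\e\chi_1,\dots,\e^q\chi_q$.

\section{Probabilistic estimates}\label{s:prob}

Let $\g$ be the product probability measure under which $\varphi$ is uniform, $\xi$ has density proportional to $e^{-c_0\xi^2}$, and the $w_n$, $0<|n|\le N$, are centred complex Gaussian variables with $E|w_n|^2=|n|^{-2}$. The constant $c_0=c_0(p,\mu)>0$ is chosen below. Functions involving $a$ are extended by zero outside $\{a^2>0\}$. We first compare $\nu_N$ with $\g$.

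\begin{proposition}\label{density}
For every $s<\infty$ the density $d\nu_N/d\g$ is bounded in $L^s(\g)$, uniformly in $N\ge2$ and in $\beta$ large.
\end{proposition}

The following lemma is used both for this and for the normal form.

\begin{lemma}\label{gauss}
Let $2\le K\le N$ and let $P\in\PP_K$ have bounded degree. Then, in $L^2(\g)$,
$$
\|P\|\lesssim[P]\,\s_K^C,\qquad\|B-B^K\|\lesssim K^{-1/2},\qquad\|\{P,B-B^K\}\|\lesssim[P]\,\s_K^CK^{-1/2}.
$$
In particular $\|B^K\|\lesssim1$ for all $K\le N$.
\end{lemma}

\begin{proof}
Powers of $\xi$ play no role, by independence. We write $P$ in the variables $w$. By Wick's formula, $E|P|^2$ is a sum over pairings. Each line of a pairing carries one frequency $n$, with $|n|\le K$, and has weight $|n|^{-2}$. Summing over the frequencies gives the first bound.

Since $E|\Pi_Kw(x)|^2=\s_K$, the function $B^K_{jl}$ is the sum of the Gaussian Wick products $\wick{w_{m_1}\cdots\bar w_{m_{j+l}}}$ of zero momentum with all $|m_i|\le K$. So $B_{jl}-B_{jl}^K$ is the sum of those with $\max|m_i|>K$. The bracket with $P$ removes from such a product one factor of frequency at most $K$. As in \eqref{alg}, this frequency is determined by the other indices. Thus $\{P,B_{jl}-B_{jl}^K\}$ is a bounded number of sums of the form
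$$
X=\sum c(n,m)\;w_{n_1}^{\iota_1}\cdots w_{n_d}^{\iota_d}\;\wick{w_{m_1}^{\iota_1'}\cdots w_{m_{d'}}^{\iota'_{d'}}},
$$
where $|c|\lesssim[P]$, the total momentum is zero, $|n_i|\le K$ and $\max|m_i|>K$. The difference $B_{jl}-B^K_{jl}$ has the same form with $d=0$ and $c=1$.

By the diagram formula \cite[Theorem 3.12]{Ja}, $E[X\bar X]$ is a sum over pairings with no line inside a Wick product. A line with both ends in $X$, or both in $\bar X$, therefore has frequency at most $K$. Its sum costs a factor $\s_K$, and it carries no net momentum. There are no such lines if $d=0$. The frequencies $k_1,\dots,k_e$ of the lines joining $X$ to $\bar X$ then satisfy $\sum\pm k_i=0$ and $\max|k_i|>K$. The largest one, say $k_1$, is determined by the others, and
$$
|k_1|^{-2}\le K^{-1}\prod_{i\ge2}|k_i|^{-1/e}.
$$
As $\sum_{k\in\Z^2\setminus0}|k|^{-2-1/e}<\infty$, these lines contribute $O(K^{-1})$, whatever the value of $N$. This proves the second and third bounds. The last assertion follows by comparing each $B^K$ with the vector obtained for $K=2$.
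\end{proof}

\begin{proof}[Proof of Proposition \ref{density}]
By Proposition \ref{red} the density is proportional to $1_{\{a^2>0\}}e^{-(\V-c_0\xi^2)}$. We follow Nelson's argument \cite{Si}, keeping track of $\e$. All the inequalities below are on $\{a^2>0\}$.

Let $\V_K$ be $\e^{-2}$ times the integral of \eqref{taylor}, with $a$ still given by \eqref{xi}. It is obtained from \eqref{V} by replacing each $B_{jl}$ in the sum by $B_{jl}^K$. We have
$$
\wick{U(|u|^2)}_\varsigma=U(y)+\sum_{m=1}^{p+1}\varsigma^mU_m(y),\qquad y=|u|^2,\quad\deg U_m\le p+1-m.
$$
For bounded $y$ we bound the sum directly. For large $y$ we use Young's inequality and $U(y)\gtrsim y^{p+1}$. With $|\varsigma|\lesssim\e^2\s_K$ this gives
$$
\wick{U(|u|^2)}_\varsigma\ge\tfrac12U(y)-C\e^2\s_K^{p+1}.
$$
Moreover $U(y)\gtrsim(y-\rho)^2$ for $y\geq0$, and
$$
\int|a+\e\Pi_Kw|^2dx-\rho=\e\big(\xi+\e(Y^K-Y)+\e\s_K\big).
$$
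By Jensen's inequality there is $c_0>0$ such that $\V_K\ge c_0\xi^2-C(Y-Y^K)^2-C\s_K^{p+1}$. This fixes $c_0$. We conclude that
$$
\V-c_0\xi^2\ge-C\s_K^{p+1}-\mathcal D_K,\qquad\mathcal D_K=|\V-\V_K|+C(Y-Y^K)^2.
$$

We have $\mathcal D_N=0$. Since $a^2\lesssim1+|\xi|+|Y|$, Lemma \ref{gauss} and \eqref{hyper} give $\|\mathcal D_K\|_{L^s(\g)}\lesssim s^CK^{-1/2}$. Optimising in $s$, we get $\g(\mathcal D_K>1)\lesssim e^{-K^c}$. For large $t$ take $K=\min\{N,\exp(ct^{1/(p+1)})\}$, with $c$ so small that $C\s_K^{p+1}\le t-1$. Then
$$
\g\big(a^2>0,\ \V-c_0\xi^2<-t\big)\lesssim\exp\big(-e^{ct^{1/(p+1)}}\big).
$$
So the unnormalised density is bounded in every $L^s(\g)$. Finally $\g(a^2>0)\ge1/2$ for large $\beta$, and $\|\V\|_{L^1(\g)}\lesssim1$. By Jensen's inequality the normalising constant is bounded below.
\end{proof}

We can now estimate the bracket of $F$ with the full energy. Fix $\mu$ as in Proposition \ref{nf}, fix $r$ and $\eta$, and choose
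\begin{equation}\label{par}
q=2r,\qquad K=\min\{N,\e^{-2q-2}\},\qquad\d=\e^{\eta/C_*}.
\end{equation}
If $c$ is small and $\beta$ is large, Proposition \ref{nf} applies to all $\l\le\min\{\beta^c,N^2\}$. For $\l>N^2$ we have $J_\l=0$ and there is nothing to prove.

\begin{proposition}\label{small}
There is $c>0$ such that, for large $\beta$ and $\l\le\min\{\beta^c,N^2\}$, the function $F$ of Proposition \ref{nf} satisfies
\begin{gather}
\nu_N\big(|F-J_\l|>\tfrac14\e^{1-2\eta}\big)+\nu_N\big(|\L F|>\tfrac14\e^{q+1-2\eta}\big)\le e^{-\beta^c},\label{tails}\\
\|\L F\|_{L^{5/4}(\nu_N)}+\|\L J_\l\|_{L^{5/4}(\nu_N)}\lesssim\beta.\label{crude}
\end{gather}
\end{proposition}

\begin{proof}
Write $X=\O(y)$ if $X$ is a polynomial of bounded degree in $(\xi,w,\bar w)$ with $\|X\|_{L^2(\g)}\lesssim y|\log\e|^C$. By \eqref{hyper} we have $\O(y)\O(y')=\O(yy')$. By \eqref{hyper} with $s$ a small power of $\beta$, and by Proposition \ref{density},
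\begin{equation}\label{tail}
X=\O(y)\quad\Longrightarrow\quad\nu_N\big(|X|>\e^{-\eta/2}y\big)\le e^{-\beta^c}.
\end{equation}

By \eqref{par} we have $\s_K\lesssim|\log\e|$. So Proposition \ref{nf}, \eqref{alg} and Lemma \ref{gauss} give
\begin{gather*}
\xi,\,B,\,B^K=\O(1),\qquad F-J_\l=\O(\e^{1-\eta}),\qquad\{F,B\}=\O(\e^{-\eta}),\\
\{F,\HH^K\}=\O(\e^{q+1-\eta}),\qquad B-B^K=\O(\e^{q+1}),\qquad\{F,B-B^K\}=\O(\e^{q+1-\eta}).
\end{gather*}
The last two quantities vanish if $K=N$. Otherwise we have used $K^{-1/2}=\e^{q+1}$.

The function $F$ commutes with $\HH_2^N-\HH_2^K$. Therefore \eqref{split}, \eqref{HK} and the chain rule yield
\begin{equation}\label{three}
\begin{split}
\L F={}&\{F,\HH^K\}+\Big(\partial_Bh(\e,\xi,B)\cdot\{F,B\}-\partial_Bh(\e,\xi,B^K)\cdot\{F,B^K\}\Big)\\
&+\partial_BR\cdot\{F,B\}.
\end{split}
\end{equation}
The first line is $\O(\e^{q+1-\eta})$. By \eqref{R}, on $\{|\zeta|\le1/2\}$ the second line is bounded by a finite sum of moduli of terms $\O(\e^{q+1-\eta})$. Since $\zeta=\O(\e)$, estimate \eqref{tails} follows from \eqref{tail}, after decreasing $c$.

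By \eqref{three} and the first bound in \eqref{R}, $|\L F|$ is everywhere bounded by a finite sum of terms $(1+a^{-1})|X|$ with $X=\O(\e^{-\eta})$. The same holds for $\L J_\l=\partial_B(h+R)\cdot\{J_\l,B\}$. Given $w$, the variable $a^2$ in \eqref{xi} has density $O(\e^{-1})$ under $\g$, so $\|a^{-1}\|_{L^{3/2}(\g)}\lesssim\e^{-1}$. H\"older's inequality and Proposition \ref{density} with $s=8$ now give
$$
\|(1+a^{-1})X\|_{L^{5/4}(\nu_N)}\lesssim\|1+a^{-1}\|_{L^{3/2}(\g)}\|X\|_{L^{30}(\g)}\lesssim\e^{-2}.
$$
This is \eqref{crude}.
\end{proof}

\section{Quasi-invariance under the excitation}\label{s:qi}

The translation $u\mapsto u+\e f$ is the time-one flow of a linear Hamiltonian. We control its action on sets of small measure as in \cite[Section 6]{GLM}.

\begin{proposition}\label{qi}
There is $c_2>0$ such that, for large $\beta$, $2\le L\le\beta$ and $f\in E_N$ with $\|f\|_{H^1}\le c_2\sqrt L$, every Borel set $\mathcal A\subset E_N$ satisfies
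$$
\nu_N(\mathcal A)\le e^{-L}\quad\Longrightarrow\quad\nu_N(\mathcal A-\e f)\le e^{-L/2}.
$$
\end{proposition}

Everything depends on the derivative of the energy at time zero,
$$
G_f(u)=\frac d{d\tau}\,\beta H_N(u+\tau\e f)\Big|_{\tau=0}.
$$

\begin{lemma}\label{Gf}
For $2\le s\le\beta$ we have $\|G_f\|_{L^s(\nu_N)}\lesssim\sqrt s\,\|f\|_{H^1}$.
\end{lemma}

\begin{proof}
We expand $\partial_{\bar u}U(|u|^2)=uU'(|u|^2)$ as in \eqref{taylor} and obtain
$$
G_f=2\Re\,e^{i\varphi}\Big(\int\nabla w\cdot\nabla\bar f\,dx+\sum_{j,l}\e^{j+l-1}\tilde U_{jl}\int\wick{w^j\bar w^l}_{\s_N}\bar f\,dx\Big),
$$
where the $\tilde U_{jl}$ are polynomials in $(a,\e^2b)$. By Proposition \ref{density} and H\"older's inequality, it is enough to bound each factor in $L^{Cs}(\g)$. We use $\e\sqrt s\le1$ throughout.

The first integral is Gaussian with variance $\|\nabla f\|_{L^2}^2$. Next,
$$
\|a^2\|_{L^{Cs}}\lesssim1+\e\sqrt s+\e^2s\lesssim1,
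$$
so every polynomial in $a$ has norm $O(1)$. The difference $\tilde U_{00}-aU'(a^2)$ is divisible by $\e^2$, and $U'(a^2)$ is divisible by $\e(\xi-\e Y)$. Hence $\e^{-1}\tilde U_{00}$ has norm $\lesssim\sqrt s+\e s\lesssim\sqrt s$.

For $j+l\ge1$, let $\Gamma(x)=\sum_{0<|n|\le N}|n|^{-2}e^{in\cdot x}$. By the Hausdorff--Young inequality, $\Gamma$ is bounded uniformly in $N$ in every Lebesgue space with finite exponent. Thus
$$
\Big\|\int\wick{w^j\bar w^l}_{\s_N}\bar f\,dx\Big\|_{L^2(\g)}^2\lesssim\iint|\Gamma(x-y)|^{j+l}|f(x)||f(y)|\,dx\,dy\lesssim\|f\|_{L^2}^2.
$$
By \eqref{hyper} the corresponding term has norm $\lesssim\e^{j+l-1}s^{(j+l)/2}\|f\|_{L^2}\le\sqrt s\,\|f\|_{L^2}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{qi}]
We may assume that $\mathcal A$ is not Lebesgue null. Translations preserve volume, so
$$
m(\tau):=\nu_N(\mathcal A-\tau\e f)=Z_N^{-1}\int_{\mathcal A}e^{-\beta H_N(u-\tau\e f)}du>0,\qquad m'(\tau)=\int_{\mathcal A-\tau\e f}G_f\,d\nu_N.
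$$
By H\"older's inequality and Lemma \ref{Gf}, $|m'|\le C\sqrt L\,\|f\|_{H^1}m^{1-1/L}$. Hence $(m^{1/L})'\le Cc_2$. If $c_2$ is small, then $m(1)^{1/L}\le e^{-1}+Cc_2\le e^{-1/2}$.
\end{proof}

\section{Almost conservation of the phonon energies}\label{s:end}

\begin{proof}[Proof of Theorem \ref{main}]
Assume first that $f=0$. Fix $\l$ and $F$ as in Proposition \ref{small}, and put
$$
T=\beta^r=\e^{-q},\qquad\kappa=\tfrac14\beta^{-\frac12+\eta},\qquad\mathcal E=\{|F-J_\l|>\kappa\}\cup\{|\L F|>\kappa/T\}.
$$
By \eqref{tails} we have $\nu_N(\mathcal E)\le e^{-\beta^c}$. Define
$$
\mathcal I=\int_{-T}^T\big((|\L F|+|\L J_\l|)\,1_{\mathcal E}\big)(u(t))\,dt.
$$

Along an orbit, the derivative of $(|F-J_\l|-\kappa)_+$ is bounded almost everywhere by $|\L(F-J_\l)|1_{\mathcal E}$. So, if $u(0)\notin\mathcal E$ and $|t|\le T$,
$$
|F-J_\l|(u(0))\le\kappa,\qquad|F-J_\l|(u(t))\le\kappa+\mathcal I,\qquad|F(u(t))-F(u(0))|\le\kappa+\mathcal I.
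$$
It follows that $|J_\l(u(t))-J_\l(u(0))|\le3\kappa+2\mathcal I$. By the invariance of $\nu_N$, H\"older's inequality and \eqref{crude},
$$
\nu_N(2\mathcal I>\kappa)\lesssim\kappa^{-1}T\beta\,\nu_N(\mathcal E)^{1/5}.
$$
We sum over $\l$. For some $c_3\in(0,1)$ and all large $\beta$, the set $\mathcal A$ of data for which \eqref{stab} fails with $c=c_3$ has measure at most $e^{-\beta^{c_3}}$.

For general $f$, the probability that $u+\e f\in\mathcal A$ equals $\nu_N(\mathcal A-\e f)$. We apply Proposition \ref{qi} with $L=\beta^{c_3}$, and the theorem follows with $c=c_3/3$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Fix $\beta\ge\beta_0$ and let $\mathbb P$ be the complex Gaussian measure with covariance $\beta^{-1}(1-\Delta)^{-1}$. We use two known facts.

The first is the construction of the Gibbs measure \cite{Si,OT}. Let $D_N$ be the density of $\nu_N$ with respect to the law of $\Pi_Nu$ under $\mathbb P$. Then $D_N$ converges in $L^1(\mathbb P)$ to the density $D$ of $\nu_\infty$.

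The second is the construction of the flow \cite{Bo,DNY}. Along a sequence $N\to\infty$, and for $\mathbb P$-almost every $u$, the truncated solutions with data $\Pi_Nu$ converge to the solution of \eqref{nls} in $C([-T,T];H^{-1})$, for every $T$. This is stated there for $\beta=1$ and $\mu=0$. The parameter $\beta$ only changes the coupling constant, which plays no role in those proofs, and $\mu$ only changes the phase. By the Cameron--Martin theorem, the same convergence holds for the data $\Pi_N(u+\e f)$ when $f\in H^1$.

Let $\mathcal A_N$ be the event that \eqref{stab} fails for the truncated solution with this datum, and let $\mathcal A_\infty$ be the event that it fails for the limit. Each $J_\l$ is continuous on $\{u\in H^{-1}:u_0\ne0\}$. Hence $1_{\mathcal A_\infty}\le\liminf1_{\mathcal A_N}$ almost surely. By Fatou's lemma and Theorem \ref{main} applied to $\Pi_Nf$,
$$
\nu_\infty(\mathcal A_\infty)\le\liminf_N\int_{\mathcal A_N}D\,d\mathbb P=\liminf_N\int_{\mathcal A_N}D_N\,d\mathbb P\le e^{-\beta^c}.
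$$
\end{proof}

\end{document}
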